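\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\gal}{\mathrm{gal}}
\DeclareMathOperator{\Gal}{Gal}

\title[Commuting rational functions in positive characteristic]{A classification result for commuting rational functions in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two commuting rational functions of degree at least two over an algebraically closed field of characteristic $p>0$ either have a common iterate, possibly up to a Frobenius map, or are quotients of affine maps of the same one-dimensional algebraic group (the case of characteristic $0$ is due to J.F. Ritt). No separability or tameness is assumed. Moreover, a function that is neither such a quotient nor purely inseparable admits only finitely many semiconjugacies, up to iteration, Frobenius and changes of coordinate.
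\end{abstract}

\maketitle

\section{Introduction}

Our purpose is to describe the pairs of commuting rational functions in positive characteristic. Throughout, $k$ is an algebraically closed field of characteristic $p>0$, rational functions are nonconstant, and $f^n$ is the $n$-th iterate of $f\in k(x)$. For a power $q$ of $p$ we put $\Phi_q(x):=x^q$. This is a bijection of $\PP(k)$, and identities involving negative iterates of $\Phi_q$ are identities between maps of that set.

\medskip

\noindent{\bf Definition.} A set $S\subset k(x)$ is \emph{dynamically affine} if there are a connected one-dimensional algebraic group $G$, a finite group $\Gamma$ of automorphisms of $G$, and a morphism $\pi:G\to\PP$ identifying $G/\Gamma$ with an open subset of $\PP$, such that each $f\in S$ satisfies
\[
f\circ\pi=\pi\circ\psi
\]
for some $\psi:G\to G$ that is an endomorphism followed by a translation. A function $f$ is dynamically affine if $\{f\}$ is.

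\medskip

The group $\Gm$ gives the power maps and the Chebyshev polynomials, elliptic curves give the Latt\`es maps, and $\Ga$ gives the additive and subadditive polynomials (see A. Bridy \cite{Bridy}).

Commuting complex rational functions were studied by G. Julia \cite{Julia} and P. Fatou \cite{Fatou}. In 1923, J.F. Ritt \cite{Ritt} proved that two of them, of degree at least two, either have a common iterate or form a dynamically affine pair. A. Eremenko \cite{Eremenko} gave an analytic proof. F. Pakovich \cite{Pak_finite,Pak_curves} strengthened the theorem to finiteness statements on semiconjugacies and invariant curves; for polynomials see also A. Medvedev and T. Scanlon \cite{MS}, and for a recent account see \cite{NZ}. These results concern characteristic $0$. In characteristic $p$, U. Zannier \cite{Zannier} solved the equation $a\circ b=c\circ d$ for polynomials under coprimality and separability hypotheses, but we know of no classification of commuting pairs, even of polynomials. Our main result supplies one.

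\begin{theorem}[Commutation Theorem]\label{T1}
Let $f,g\in k(x)$ have degree at least $2$ and satisfy $f\circ g=g\circ f$. Then at least one of the following holds.
\begin{enumerate}
\item[$(1)$] $f^m=g^n$ for some $m,n\geq1$.
\item[$(2)$] After conjugating $f$ and $g$ by the same M\"obius transformation, both belong to $\FF_q(x)$ for some $q$, and $f^m=\Phi_q^{\,b}\circ g^n$ for some $b\in\ZZ$ and some $m,n\geq0$, not both zero.
\item[$(3)$] The pair $\{f,g\}$ is dynamically affine.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{C1}
Let $f,g\in k[x]$ be commuting polynomials of degree at least $2$ for which $(1)$ and $(2)$ fail. After conjugating them by the same polynomial of degree one, they are of one of the following forms:
\begin{enumerate}
\item[$(a)$] $f=ax^m$ and $g=bx^n$;
\item[$(b)$] $f=\pm D_m$ and $g=\pm D_n$, where $D_m(x+x^{-1})=x^m+x^{-m}$;
\item[$(c)$] $f=A+a$ and $g=B+b$, with $A,B$ additive polynomials and $a,b\in k$;
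\item[$(d)$] $f(x^e)=(A(x))^e$ and $g(x^e)=(B(x))^e$, with $A,B$ additive polynomials and $e\geq2$ prime to $p$.
\end{enumerate}
\end{corollary}

Both departures from Ritt's list are necessary. Every $f\in\FF_q(x)$ commutes with $\Phi_q\circ f$. For $t$ transcendental over $\FF_p$, the additive polynomials $x^p+tx$ and $x^p+(t+1)x$ commute, and their multipliers at $0$ show that $(1)$ and $(2)$ fail.

Theorem \ref{T1} will be deduced from the following more precise statement.

\begin{theorem}[Finiteness Theorem]\label{T2}
For each $d\geq2$ there is a constant $C(d)$, independent of $k$ and $p$, with the following properties. Let $f\in k(x)$ have separable degree $d$ and not be dynamically affine.
\begin{enumerate}
\item[$(1)$] There are $h_1,\ldots,h_s\in k(x)$, with $s\leq C(d)$, such that whenever $h,f'\in k(x)$ satisfy $h\circ f=f'\circ h$, we have
\[
h=\mu\circ\Phi_p^{\,c}\circ h_i\circ f^n
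\]
for some $i$, some $n\geq0$, $c\in\ZZ$, and a M\"obius transformation $\mu$.
\item[$(2)$] Suppose either that $f\in\FF_q(x)$ and $\Phi:=\Phi_q$, or that no conjugate of $f$ is defined over a finite field and $\Phi:=\id$. There are finitely many $g_i\in k(x)$ commuting with $f$ such that every $g\in k(x)$ commuting with $f$ equals $\Phi^b\circ g_i\circ f^n$ for some $i$, some $n\geq0$ and $b\in\ZZ$.
\item[$(3)$] Let $g\in k(x)$ and let $Y\subset\PP\times\PP$ be an irreducible curve, invariant under $(f,g)$ and dominating both factors. For some $m,n\geq0$, both projections of the curve $(f^m,g^n)(Y)$ have separable degree at most $C(d)$.
\end{enumerate}
\end{theorem}

One step of our proof resembles the argument, going back to H.A. Schwarz, by which E. Baro, J. de Vicente and M. Otero \cite{BdVO} turn an algebraic addition theorem into a rational one. They adjoin translates of a map until the degree of a minimal polynomial stops dropping, and from then on the polynomial is compatible with translation. Here the substitution $x\mapsto f(x)$ plays the role of translation. Once the degree has stopped dropping, $f$ lifts to a single-valued map on the splitting field (Lemma \ref{descent}). We also control how long the process takes: if the degree stays for many steps at an intermediate value, an algebraic group appears (Lemma \ref{plateau}). The same stabilization underlies the limit degree of difference algebra, see \cite{CH}.

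The closest earlier work is Pakovich's. The reduction to primitive semiconjugacies, the passage to Galois closures of genus at most one, and the plan of bounding chains of semiconjugacies in order to reach Ritt's theorem are his \cite{Pak_semi,Pak_finite}. Lemma \ref{descent} is a field-theoretic form of the first two, and the genus estimate in Lemma \ref{plateau} should be compared with \cite{Pak_genus}. Statements related to the first half of Lemma \ref{down} appear in \cite{Milnor} over $\mathbb{C}$ and in \cite{Medvedev} for difference fields. Over $\mathbb{C}$, dynamically affine maps are recognized from their ramification, by means of orbifolds. This fails in characteristic $p$, where every polynomial $x+P(x^p)$ is unramified over the affine line, just as a separable additive polynomial is. We recognize them instead from their symmetries, and this is what allows wild ramification.

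\section{The Commutation Theorem.}

Fix an algebraic closure $\Omega$ of $k(x)$. A \emph{curve field} is the perfect closure $K\subset\Omega$ of a finitely generated extension $K_0\neq k$ of $k$, and $K_0$ is a \emph{model} of $K$. The models of $K$ are the fields $K_0^{p^c}$, $c\in\ZZ$. Their smooth projective curves are Frobenius twists of one another. So they have the same genus and the same automorphisms, and we identify their sets of points with the set $X_K$ of places of $K/k$. An \emph{automorphism} of $X_K$ always means an automorphism of these curves.

A $k$-embedding $\alpha:E\to K$ of curve fields induces a surjection $X_K\to X_E$. We call it a \emph{map} of \emph{degree} $[K:\alpha E]$, and a \emph{projection} if $\alpha$ is an inclusion. Given a model of $K$, there is a model of $E$ for which the map is a separable morphism of that degree. Hence ramification indices, Galois groups and the Riemann--Hurwitz formula can be used as for separable morphisms. \emph{The degree of a rational function, viewed as a map, is its separable degree.}

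Write $(K/E)^{\gal}$ for the Galois closure of $K/E$ in $\Omega$. If $E\subset E'$ and $[E'K:E']=[K:E]$, then a primitive element of $K/E$ has the same minimal polynomial over $E$ and over $E'$. In that case
\begin{equation}\label{base}
(E'K/E')^{\gal}=E'\cdot(K/E)^{\gal}.
\end{equation}

A subset $G\subset X_K$ is a \emph{group locus} if either $K$ has genus $1$ and $G=X_K$, or $K$ has genus $0$ and $X_K\setminus G$ has one or two points. Then $G$ is an elliptic curve, $\Ga$ or $\Gm$, which we call its \emph{type}. The operation $(u,v,w)\mapsto u-v+w$ on $G$ depends neither on the origin nor on the model. Given group loci $G\subset X_K$ and $G'\subset X_E$, a map $X_K\to X_E$ is \emph{affine} if it sends $G$ to $G'$ and preserves this operation. For suitable origins and models, it is then a separable isogeny. We will use the following standard facts.

\begin{enumerate}
\item[(A1)] An automorphism of $X_K$ preserving $G$ is affine. Its linear part lies in $k^*$ if $G=\Ga$, and in a group of order at most $24$ otherwise. If it is not a translation, it has at least one and at most four fixed points in $G$.
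\item[(A2)] The quotient of $G$ by a finite group $T$ of translations is a group locus of the same type, and the projection is affine. An automorphism normalizing $T$ induces a translation of $G/T$ only if it is itself a translation. Conversely, an affine map is a Galois covering whose group consists of translations. It is unramified over $G'$, and $G$ is the preimage of $G'$.
\item[(A3)] If two of the maps $\psi$, $\psi'$, $\psi'\circ\psi$ are affine, so is the third.
\end{enumerate}
For the least obvious case of (A3), note that if $\psi'$ and $\psi'\circ\psi$ are affine, then $\psi(u-v+w)-\psi(u)+\psi(v)-\psi(w)$ takes finitely many values on the connected variety $G^3$, so it is zero.

\begin{center}
\emph{In all the lemmas, $f\in k(x)$ has separable degree $d\geq2$, $F$ is the perfect closure of $k(x)$, and $\sigma$ is any $k$-automorphism of $\Omega$ with $\sigma x=f(x)$.}
\end{center}

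A curve field $K$ is \emph{stable} if $\sigma K\subset K$. In that case $\sigma$ induces a map $\phi_K:X_K\to X_K$; for instance, $\phi_F=f$. Composita of stable fields are stable, and so are their images under powers of $\sigma$. If $E\subset K$ are stable, computing $[K:\sigma E]$ in two ways gives $[K:\sigma K]=[E:\sigma E]$. Passing through the compositum with $F$, we see that every $\phi_K$ has degree $d$. By Riemann--Hurwitz, \emph{every stable field has genus at most $1$}.

Let $Z\subset X_K$ be a finite set with $\phi_K^{-1}(Z)\subset Z$. Since $\phi_K$ is onto, each point of $Z$ has exactly one preimage. Again by Riemann--Hurwitz, $Z$ has at most two points, and none if the genus is $1$. We denote by $Z_K$ the largest such set.

A \emph{group field} is a stable field $K$ with a group locus $G$ for which $\phi_K$ is affine. Every point of $G$ then has $d$ preimages, so $G=X_K\setminus Z_K$ is determined by $K$. Stable fields of genus $1$ are group fields, and $\sigma$ carries group fields to group fields.

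Finally, let $N/E$ and $N'/E'$ be Galois extensions of curve fields with $\sigma N'\subset N$ and $\sigma E'\subset E$. Then $\theta(\gamma):=\sigma^{-1}\gamma\sigma$ defines a homomorphism $\Gal(N/E)\to\Gal(N'/E')$, and the map $\psi:X_N\to X_{N'}$ induced by $\sigma$ satisfies
\begin{equation}\label{theta}
\psi\circ\gamma=\theta(\gamma)\circ\psi .
\end{equation}
If $N=E\cdot\sigma N'$, then $\theta$ is injective.

We begin with the counterpart of Schwarz's argument. An extension $K/E$ of stable fields is \emph{primitive} if $K=E\cdot\sigma K$.

\begin{lemma}\label{descent}
Let $E\subset K$ be stable fields.
\begin{enumerate}
\item[$(1)$] For all large $n$, the field $E\cdot\sigma^nK$ is primitive over $E$.
\item[$(2)$] If $K/E$ is primitive, then $(K/E)^{\gal}$ is stable and primitive over $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
The fields $K_n:=E\cdot\sigma^nK$ are stable and decrease with $n$. Their degrees over $E$ are eventually constant, and from then on $K_n=K_{n+1}=E\cdot\sigma K_n$. This proves $(1)$.

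For $(2)$, put $N:=(K/E)^{\gal}$. We have $[E\cdot\sigma K:E]=[K:E]=[\sigma K:\sigma E]$. So (\ref{base}) applies to $\sigma K/\sigma E$ and $\sigma E\subset E$, and gives $N=E\cdot\sigma N$.
\end{proof}

The next two lemmas show that a single group field controls everything that commutes with $f$.

\begin{lemma}\label{up}
Let $E$ be a group field and let $K\supset E$ be stable. Then $K$ is a group field and the projection $\pi:X_K\to X_E$ is affine.
\end{lemma}
\begin{proof}
Let $G$ be the group locus of $E$, and assume first that $K/E$ is Galois. Let $Z$ be the finite set of points of $X_K$ that are ramified for $\pi$ or lie outside $\pi^{-1}(G)$. It is a union of fibres of $\pi$. If $y\notin Z$, then $\pi\circ\phi_K=\phi_E\circ\pi$ is unramified at $y$ and sends $y$ into $G$, so $\phi_K(y)\notin Z$. Thus $\phi_K^{-1}(Z)\subset Z$, and consequently $\phi_E^{-1}(\pi(Z))\subset\pi(Z)$.

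It follows that $Z\subset Z_K$ and $\pi(Z)\subset Z_E=X_E\setminus G$. If $K$ has genus $0$, so does $E$, and $Z$ is not empty. Hence $G':=X_K\setminus Z=\pi^{-1}(G)$ is a group locus in all cases. The Galois group acts freely on $G'$, so by (A1) it consists of translations. Therefore $\pi$ is affine by (A2), and $\phi_K$ is affine by (A3).

In general, Lemma \ref{descent} gives $n\geq0$ and a stable Galois extension $N/E$ containing $\sigma^nK$. The projection $X_N\to X_E$ is affine by the first case. The projection $X_E\to X_{\sigma^nE}$ is affine because $\phi_E^n$ is. So $N/\sigma^nE$ is Galois, and its group consists of translations. By (A2) and (A3), the intermediate field $\sigma^nK$ has a group locus for which $X_{\sigma^nK}\to X_{\sigma^nE}$ is affine. Applying $\sigma^{-n}$ shows that $\pi$ is affine, and then so is $\phi_K$.
\end{proof}

\begin{lemma}\label{down}
If there is a group field, then the set of all rational functions commuting with $f$ is dynamically affine.
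\end{lemma}
\begin{proof}
Let $E$ be a group field. By Lemma \ref{descent} for $F\subset FE$, there is a primitive Galois extension $N/F$ containing some $\sigma^nE$. By Lemma \ref{up}, $N$ is a group field. Let $G$ be its group locus and $\Gamma:=\Gal(N/F)$. Since $N/F$ is primitive, (\ref{theta}) holds for $\phi_N$ with $\theta$ an automorphism of $\Gamma$. Hence the finite set $\Gamma\cdot Z_N$ contains its preimage under $\phi_N$, and so it equals $Z_N$. In other words, $\Gamma$ preserves $G$.

Let $T$ be the normal subgroup of translations in $\Gamma$. As $\phi_N$ is affine, $\theta(T)\subset T$. So the fixed field $N^T$ is stable, and it is a group field by (A2) and (A3). Replacing $N$ by $N^T$, we may assume that $\Gamma$ contains no translation other than the identity.

Now $\Gamma$ has a fixed point in $G$. If $\Gamma$ is cyclic, this follows from (A1). Otherwise $p\in\{2,3\}$, $G$ is a supersingular elliptic curve, and $\Gamma$ has a normal subgroup of order $p$ (see \cite[Appendix A]{Silverman}). This subgroup has exactly one fixed point, since $G$ has no point of order $p$, and $\Gamma$ fixes it. We take a fixed point of $\Gamma$ as the origin of $G$.

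Let $g$ commute with $f$, and let $\tau$ be a $k$-automorphism of $\Omega$ with $\tau x=g(x)$. Then $\sigma\tau=\tau\sigma\gamma$, where $\gamma$ fixes $F$ pointwise and so acts on $N$ as an element of $\Gamma$. It follows that $\tau N$ is stable, and that $\tau$ identifies $\phi_{\tau N}$ with the composition of $\phi_N$ and an element of $\Gamma$. Thus $\tau N$ is a group field. It is Galois over $\tau F$, and $\Gal(\tau N/\tau F)$ contains no translation other than the identity.

By Lemma \ref{up}, $K:=N\cdot\tau N$ is a group field whose projections to $X_N$ and $X_{\tau N}$ are affine. An element of $\Gal(K/N)$ is therefore a translation. It fixes $\tau F\subset F$, so it restricts to an element of $\Gal(\tau N/\tau F)$. This restriction is again a translation, hence the identity. We conclude that $K=N$. So $\tau N\subset N$, and the map $\psi:X_N\to X_N$ induced by $\tau$ is affine.

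Take as model of $N$ the separable closure $N_0$ of $k(x)$ in $N$. The elements of $\tau N_0$ are separable over $k(g(x))$, hence over $k(x)$, so $\tau N_0\subset N_0$. For this model $\psi$ is a morphism, the projection $\pi:X_N\to\PP$ is the quotient by $\Gamma$, and $g\circ\pi=\pi\circ\psi$. The triple $(G,\Gamma,\pi)$ does not depend on $g$.
\end{proof}

We turn to the construction of group fields. They will come from maps with many symmetries.

\begin{lemma}\label{equivariant}
Let $\psi:X_K\to X_E$ have degree at most $d$, and let $G\subset X_K$ and $G'\subset X_E$ be group loci of the same type. Let $T$ be a group of more than $2d$ translations of $G$. Suppose that for each $t\in T$ there is a translation $t'$ of $G'$ with $\psi\circ t=t'\circ\psi$. Then $\psi$ is affine.
\end{lemma}
\begin{proof}
Choose models for which $\psi$ is a separable morphism. Every nonconstant morphism of elliptic curves is affine, so assume that the genus is $0$. The set $\psi^{-1}(X_E\setminus G')$ is $T$-invariant and has at most $2d$ points. Since $T$ acts freely on $G$, this set does not meet $G$. Thus $\psi(G)\subset G'$.

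For $\Gm$, this makes $\psi$ a monomial. For $\Ga$, it makes $\psi$ a polynomial of degree at most $d$. Then $\psi(u+v)-\psi(u)-\psi(v)+\psi(0)$ has degree at most $d$ in $v$ and vanishes for all $v\in T$, so it is zero.
\end{proof}

\begin{lemma}\label{symmetries}
Suppose that there is no group field. Let $K$ be stable, and let $\Gamma$ be a group of automorphisms of $X_K$ with $\phi_K\circ\Gamma\subset\Gamma\circ\phi_K$. Then $|\Gamma|\leq8d^3$. In particular, every primitive extension has degree at most $8d^3$.
\end{lemma}
\begin{proof}
The genus of $K$ is $0$. The relation $\phi_K\circ\gamma=\theta(\gamma)\circ\phi_K$ defines an endomorphism $\theta$ of $\Gamma$. It also shows that $\Gamma$ preserves the set $R$ of ramification points of $\phi_K$, and $1\leq|R|\leq2d-2$. Suppose that $|\Gamma|>8d^3$. A M\"obius transformation is determined by three values, so $|R|\leq2$.

If $\Gamma$ preserves a pair of points, let $G=\Gm$ be its complement. The subgroup $T$ of translations has index at most $2$ in $\Gamma$. So $T\cap\theta^{-1}(T)$ has index at most $4$, and has more than $2d$ elements.

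Otherwise $\Gamma$ acts on $G=X_K\setminus R=\Ga$. Its subgroup $T$ of translations is not trivial, for otherwise $\Gamma$ would be abelian and would fix a second point. The group $\Gamma/T\subset k^*$ acts freely on $T\setminus\{0\}$, whence $|T|^2\geq|\Gamma|$ and $|T|>2d$. Also $\theta(T)\subset T$, because $T=\{\gamma\in\Gamma\mid\gamma^p=1\}$.

In both cases Lemma \ref{equivariant} shows that $K$ is a group field, a contradiction. The last assertion follows by applying the first to the Galois group of the Galois closure, using Lemma \ref{descent}\,(2) and (\ref{theta}).
\end{proof}

Now let $E$ be any stable field. For $n\in\ZZ$ put
\[
B_n:=\sigma^{-n}E\cdot F,\qquad r_n:=[B_n:\sigma B_{n+1}]=[E\cdot\sigma^nF:E\cdot\sigma^{n+1}F].
\]
Thus $r_n$ is the degree of the minimal polynomial of $x$ over $\sigma B_{n+1}=\sigma^{-n}E\cdot\sigma F$. These fields increase with $n$, so $r_{n+1}\leq r_n$. The $B_n$ are stable and $\sigma B_{n+1}\subset B_n\subset B_{n+1}$, so
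\begin{equation}\label{index}
[B_{n+1}:B_n]=d/r_n.
\end{equation}

To bound the time that $r_n$ needs to go from $d$ to $1$, we use two classical theorems.

\emph{Castelnuovo's inequality} \cite[Theorem 3.11.3]{Stichtenoth}: if a function field is the compositum of two subfields of genera $g_1,g_2$ and indices $n_1,n_2$, its genus is at most $n_1g_1+n_2g_2+(n_1-1)(n_2-1)$.

\emph{Dickson's theorem} (see \cite{Faber}): a finite subgroup of $\mathrm{PGL}_2(k)$ preserves a set of one or two points of $\PP(k)$, or has order at most $60$, or is isomorphic to $\mathrm{PSL}_2(\FF_q)$ or $\mathrm{PGL}_2(\FF_q)$ with $q\geq4$.

\begin{lemma}\label{plateau}
There is an integer $M$, depending only on $d$, with the following property. If, for some stable $E$, the sequence $(r_n)$ takes the same value $r$ at $M$ consecutive indices and $1<r<d$, then there is a group field.
\end{lemma}
\begin{proof}
Put $c:=\max\{24,d\}$ and choose $\ell$ and $m$, depending only on $d$, with
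\[
2^\ell>2cd,\qquad m\geq(c+1)(\ell+1),\qquad 2^m>\max\{60,(d^2)!\}.
\]
We will take $M=t+m$, with $t$ chosen in Step 1. Replacing $E$ by $\sigma^{-j}E$ shifts the indices by $j$, so we may assume that $r_n=r$ for $0\leq n<M$. By (\ref{index}), each step of the tower $B_0\subset\cdots\subset B_M$ has degree $e:=d/r\geq2$.

Let $i,j,s\geq0$ with $i+j+s\leq M$. The field $\sigma^sB_{j+s}$ has index $r^s$ in $B_j$, and $B_{j+i}=B_j\cdot\sigma^sB_{j+s+i}$. Both $B_{j+i}/B_j$ and $B_{j+s+i}/B_{j+s}$ have degree $e^i$. Hence (\ref{base}) gives
\begin{equation}\label{shift}
(B_{j+i}/B_j)^{\gal}=B_j\cdot\sigma^s\big((B_{j+s+i}/B_{j+s})^{\gal}\big).
\end{equation}

\smallskip

\emph{Step 1: a Galois closure of genus at most $1$.} Let $D:=d^m$. The field $(B_m/B_0)^{\gal}$ has degree at most $D!$ over $B_0$. It is the compositum of at most $D$ conjugates of $B_m$, each of genus at most $1$. By repeated use of Castelnuovo's inequality, its genus is at most a number $\kappa\geq 1$ that depends only on $d$. Choose $t$, depending only on $d$, with $2^t\geq\kappa\,D!$, and put $N:=(B_{t+m}/B_t)^{\gal}$.

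By (\ref{shift}), $\sigma^tN$ is a subfield of $(B_m/B_0)^{\gal}$, of index at least $r^t/D!\geq\kappa$. If $N$ had genus at least $2$, Riemann--Hurwitz would force $(B_m/B_0)^{\gal}$ to have genus greater than $\kappa$. So $N$ has genus at most $1$.

Shift the indices by $t$, so that $N=(B_m/B_0)^{\gal}$, and put $\Gamma_j:=\Gal(N/B_j)$ for $0\leq j\leq m$.

\smallskip

\emph{Step 2: $\Gamma_0$ preserves a group locus $G\subset X_N$.} This is clear in genus $1$. In genus $0$ we apply Dickson's theorem, noting that $|\Gamma_0|\geq2^m>60$. Suppose that $\Gamma_0$ is $\mathrm{PSL}_2(\FF_q)$ or $\mathrm{PGL}_2(\FF_q)$ with $q\geq4$. Its nontrivial normal subgroups have index at most $2$, so it acts faithfully on the $e^2\geq4$ cosets of $\Gamma_2$. Then $|\Gamma_0|\leq(d^2)!$, against the choice of $m$. So $\Gamma_0$ preserves a set of one or two points, and we let $G$ be its complement.

Let $T_j$ be the group of translations in $\Gamma_j$, and let $\Lambda_j\cong\Gamma_j/T_j$ be the group of linear parts. Both decrease with $j$.

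\smallskip

\emph{Step 3: reduction to a constant linear part.} From here on we only need that $N/B_0$ is Galois, contains $B_{\ell+1}$, and has a Galois group that preserves $G$. We claim that we may assume in addition that
\begin{equation}\label{linear}
\Lambda_0=\Lambda_1=\cdots=\Lambda_{\ell+1}\quad\text{and}\quad|\Lambda_0|\leq c.
\end{equation}

Suppose first that $G=\Ga$ and $T_0=T_{\ell+1}$. Then $N^{T_0}$ is Galois over $B_0$ and contains $B_{\ell+1}$. Its Galois group is cyclic and fixes a point of $G/T_0\cong\Ga$. So it acts by translations on the complement $\Gm$ of that point. Replacing $N$ by $N^{T_0}$ and $G$ by this $\Gm$ gives (\ref{linear}).

In all other cases $|\Lambda_{\ell+1}|\leq c$. For $G\neq\Ga$ this is (A1). For $G=\Ga$, there is $j\leq\ell$ with $T_j\neq T_{j+1}$. Then $T_j/T_{j+1}$ is a nonzero vector space over the field $\FF_p(\Lambda_{j+1})$ with at most $e$ elements, so $|\Lambda_{j+1}|<e\leq c$.

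Therefore $\Lambda_j$ drops at most $c-1$ times between $j=\ell+1$ and $j=(c+1)(\ell+1)\leq m$. It is thus constant at $\ell+2$ consecutive indices, and another shift gives (\ref{linear}).

\smallskip

\emph{Step 4: the group field.} For $0\leq j\leq\ell+1$ let $A_j:=N^{T_j}$, with group locus $G/T_j$. By (\ref{linear}), each $T_j$ is normal in $\Gamma_0$, and $[T_j:T_{j+1}]=e$ for $j\leq\ell$. We claim that
\[
A_{j+\ell}=(B_{j+\ell}/B_j)^{\gal}\qquad\text{for }j=0,1.
\]
Indeed, let $H\subset\Gamma_{j+\ell}/T_{j+\ell}$ be a normal subgroup of $\Gamma_j/T_{j+\ell}$. It meets the normal subgroup $T_j/T_{j+\ell}$ trivially, so it commutes with these $e^\ell>4$ translations. By (A1), an automorphism that is not a translation commutes with at most four translations, since they permute its fixed points freely. So $H$ consists of translations, and by (A2) it is trivial. This proves the claim.

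Now (\ref{shift}) reads $A_\ell=B_0\cdot\sigma A_{\ell+1}$. In particular $A_\ell$ is stable. Moreover, $\sigma$ induces a map $\psi:X_{A_\ell}\to X_{A_{\ell+1}}$ of degree at most $[B_0:\sigma B_1]=r$. It satisfies (\ref{theta}) for a homomorphism
\[
\theta:\Gamma_0/T_\ell\longrightarrow\Gamma_1/T_{\ell+1}.
\]
The source contains $e^\ell$ translations, and the translations of the target have index at most $c$. So $\theta$ sends a group of at least $e^\ell/c>2d$ translations to translations. By Lemma \ref{equivariant}, $\psi$ is affine. Finally, $\phi_{A_\ell}$ is $\psi$ followed by the affine projection $X_{A_{\ell+1}}\to X_{A_\ell}$. Hence $A_\ell$ is a group field.
\end{proof}

The last lemma is the Finiteness Theorem in the language of fields.

\begin{lemma}\label{finite}
There is a constant $C(d)$ such that, if there is no group field, then:
\begin{enumerate}
\item[$(1)$] for each stable $E$ there is $a\in\ZZ$ such that $E\cdot\sigma^aF$ has degree at most $C(d)$ over both $E$ and $\sigma^aF$;
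\item[$(2)$] the stable fields form at most $C(d)$ orbits under the powers of $\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
$(1)$ The fields $E\cdot\sigma^nF$ contain $E$ and decrease as $n$ grows, so $r_n=1$ for large $n$. The fields $B_n$ contain $F$ and decrease as $n\to-\infty$, so by (\ref{index}) we have $r_n=d$ for very negative $n$. Let $a$ be the least integer with $r_a<d$. Replacing $E$ by $\sigma^{-a}E$, we may assume that $a=0$. Since $(r_n)$ is nonincreasing, Lemma \ref{plateau} shows that $r_n=1$ for $n\geq b:=dM$.

From $r_{-1}=d$ we get $B_0=B_{-1}=F\cdot\sigma B_0$, so $B_0=EF$ is primitive over $F$. From $r_b=1$ we get that $E':=E\cdot\sigma^bF$ is primitive over $E$. Also $[EF:E']=r_0\cdots r_{b-1}\leq d^b$. By Lemma \ref{symmetries},
\[
[EF:F]\leq8d^3\qquad\text{and}\qquad[EF:E]\leq8d^{\,b+3}.
\]

$(2)$ A compositum of primitive extensions of a stable field $K$ is primitive. By Lemma \ref{symmetries}, $K$ therefore has a largest primitive extension $\widehat K$, of degree at most $8d^3$. It is Galois over $K$ by Lemma \ref{descent}\,(2).

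Each orbit contains a field $E$ with $a=0$, and then $\sigma^bF\subset E'\subset\widehat F$. The extension $\widehat F/\sigma^bF$ is separable, of degree at most $8d^{\,b+3}$. So the number of possible $E'$ is bounded in terms of $d$.

Fix $E'$, and consider the stable fields $E$ over which it is primitive. A stable field containing $E'$ is primitive over $E$ if and only if it is primitive over $E'$, because $E'=E\cdot\sigma E'$. Hence $\widehat E=\widehat{E'}=:N$, and $N/E$ is Galois. As $E$ varies, the groups $\Gal(N/E)$ generate a group $\Gamma$ of automorphisms of $X_N$, and $\phi_N\circ\Gamma\subset\Gamma\circ\phi_N$ by (\ref{theta}). By Lemma \ref{symmetries}, $|\Gamma|\leq8d^3$. Each $E$ is the fixed field of a subgroup of $\Gamma$, which bounds their number in terms of $d$.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of the Finiteness Theorem]
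By Lemma \ref{down} there is no group field, whatever the choice of $\sigma$. For $h\in k(x)$ let $F_h$ be the perfect closure of $k(h)$, so that $\sigma^nF_h=F_{h\circ f^n}$ for $n\geq0$. Let $W$ be the group of the bijections $\nu=\mu\circ\Phi_p^{\,c}$ of $\PP(k)$, with $\mu$ a M\"obius transformation and $c=c(\nu)\in\ZZ$. By the description of the models of a curve field, $F_h=F_{h'}$ if and only if $h=\nu\circ h'$ for some $\nu\in W$.

\smallskip

$(1)$ If $h\circ f=f'\circ h$, then $F_h$ is stable. For each orbit in Lemma \ref{finite}\,(2) that contains such a field, choose a corresponding function $h_i$ of least separable degree. Every $F_h$ is then $\sigma^nF_{h_i}$ for some $i$ and some $n\geq0$. So $h=\nu\circ h_i\circ f^n$ with $\nu\in W$.

\smallskip

$(2)$ Make the same choice among the functions that commute with $f$. We obtain finitely many $h_i$ commuting with $f$ such that every $g$ commuting with $f$ equals $\nu\circ h_i\circ f^n$, with $\nu\in W$ and $n\geq0$. Since $h_i\circ f^n$ is onto and commutes with $f$, the element $\nu$ lies in the centralizer $W_f$ of $f$ in $W$.

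The kernel of the homomorphism $c:W_f\to\ZZ$ is finite by Lemma \ref{symmetries}. Suppose that $c$ is not zero, and take $\mu\circ\Phi_{q'}\in W_f$ with $q'>1$. By Lang's theorem \cite{Lang}, there is $\lambda\in\mathrm{PGL}_2(k)$ with $\mu=\lambda\circ(\lambda^{(q')})^{-1}$, where $\lambda^{(q')}$ is obtained by raising the coefficients of $\lambda$ to the power $q'$. So $\lambda$ conjugates $\mu\circ\Phi_{q'}$ to $\Phi_{q'}$. It therefore conjugates $f$ to a function commuting with $\Phi_{q'}$, that is, to an element of $\FF_{q'}(x)$.

Under either hypothesis of $(2)$, it follows that $\Phi$ generates a subgroup of finite index in $W_f$. Choose representatives $\nu_j$ of its right cosets with $c(\nu_j)\geq0$. The rational functions $\nu_j\circ h_i$ are the required $g_i$.

\smallskip

$(3)$ Embed the function field $k(x,y)$ of $Y$ in $\Omega$ over $k(x)$. As $Y$ is invariant, we can choose $\sigma$ with $\sigma x=f(x)$ and $\sigma y=g(y)$. The perfect closure $E$ of $k(y)$ is then stable. Let $a$ be as in Lemma \ref{finite}\,(1). If $a\geq0$, the curve $(f^a,\id)(Y)$ has curve field $E\cdot\sigma^aF$, and its projections correspond to the subfields $\sigma^aF$ and $E$. If $a<0$, apply $\sigma^{-a}$ and use the curve $(\id,g^{-a})(Y)$.
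\end{proof}

\begin{proof}[Proof of the Commutation Theorem]
Suppose first that $f$ is purely inseparable, so $f=\mu\circ\Phi_q$. By Lang's theorem, as above, we may conjugate $f$ to $\Phi_q$. Then $g\in\FF_q(x)$, and $(2)$ holds with $(m,n,b)=(1,0,1)$. We may thus assume that $f$ has separable degree $d\geq2$.

Suppose next that $f$ is dynamically affine, with $f\circ\pi=\pi\circ\psi$. Embed $k(G)$ in $\Omega$ over $k(x)$ by means of $\pi$, and choose $\sigma$ extending $\psi^*$. The perfect closure of $k(G)$ is a group field, so $(3)$ holds by Lemma \ref{down}.

In the remaining case, conjugate $f$ into some $\FF_q(x)$ if this is possible, and apply Theorem \ref{T2}\,(2) to the iterates of $g$. Two of them, $g^u$ and $g^v$ with $u<v$, involve the same $g_i$:
\[
g^u=\Phi^{b_1}\circ g_i\circ f^{n_1},\qquad g^v=\Phi^{b_2}\circ g_i\circ f^{n_2}.
\]
Comparing separable degrees gives $n_2\geq n_1$. So $g^v=\Phi^{b_2-b_1}\circ f^{n_2-n_1}\circ g^u$, and since $g^u$ is onto,
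\begin{equation}\label{relation}
f^{n_2-n_1}=\Phi^{b_1-b_2}\circ g^{v-u}.
\end{equation}
If $\Phi=\id$, then $n_2>n_1$ because $\deg g\geq2$, and $(1)$ holds.

Let $\Phi=\Phi_q$. By Theorem \ref{T2}\,(2), only finitely many functions of a given degree commute with $f$: for each $i$, the separable degree determines $n$, and then the degree determines $b$. Raising coefficients to the power $q$ permutes these functions. Hence $g\in\FF_{q^s}(x)$ for some $s\geq1$. By (\ref{relation}), $g^{v-u}$ commutes with $\Phi_q$. So the $s$-th iterate of (\ref{relation}) gives $(2)$, with $q^s$ in place of $q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Since $(2)$ fails, $f$ is not purely inseparable, by the first paragraph of the preceding proof. By Theorem \ref{T1}, the pair $\{f,g\}$ is dynamically affine. Extend $\pi$ to the smooth completion of $G$. The finite nonempty set $\pi^{-1}(\infty)$ is its own preimage under the lift of $f$, so it lies outside $G$. Hence $G$ is $\Gm$ or $\Ga$. After a conjugation by a polynomial of degree one, and an inversion of $\Gm$ if necessary, $\pi$ is $x$ or $x+x^{-1}$ on $\Gm$, or $x^e$ on $\Ga$ with $e$ prime to $p$.

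If $\Gamma$ is trivial, we obtain $(a)$ or $(c)$. Otherwise, let $\psi$ be the lift of $f$ or of $g$, and let $1\neq\gamma\in\Gamma$. Then $\psi\circ\gamma=\gamma'\circ\psi$ for some $\gamma'\in\Gamma$, and $\gamma'\neq1$ by (A2). So $\psi$ sends the origin to a fixed point of $\gamma'$, which is $\pm1$ in $\Gm$ and $0$ in $\Ga$. This gives $(b)$ or $(d)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BdVO} E. Baro, J. de Vicente and M. Otero. An extension result for maps admitting an algebraic addition theorem. \emph{J. Geom. Anal.} 29 (2019), 316--327.

\bibitem{Bridy} A. Bridy. The Artin--Mazur zeta function of a dynamically affine rational map in positive characteristic. \emph{J. Th\'eor. Nombres Bordeaux} 28 (2016), 301--324.

\bibitem{CH} Z. Chatzidakis and E. Hrushovski. An invariant for difference field extensions. \emph{Ann. Fac. Sci. Toulouse Math.} 21 (2012), 217--234. arXiv:0902.0844.

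\bibitem{Eremenko} A. Eremenko. Some functional equations connected with the iteration of rational functions. \emph{Leningrad Math. J.} 1 (1990), 905--919.

\bibitem{Faber} X. Faber. Finite $p$-irregular subgroups of $\mathrm{PGL}_2(k)$. \emph{La Matematica} 2 (2023), 479--522.

\bibitem{Fatou} P. Fatou. Sur l'it\'eration analytique et les substitutions permutables. \emph{J. Math. Pures Appl.} (9) 2 (1923), 343--384.

\bibitem{Julia} G. Julia. M\'emoire sur la permutabilit\'e des fractions rationnelles. \emph{Ann. Sci. \'Ecole Norm. Sup.} (3) 39 (1922), 131--215.

\bibitem{Lang} S. Lang. Algebraic groups over finite fields. \emph{Amer. J. Math.} 78 (1956), 555--563.

\bibitem{Medvedev} A. Medvedev. Grouplike minimal sets in ACFA and in $T_A$. \emph{J. Symbolic Logic} 75 (2010), 1462--1488.

\bibitem{MS} A. Medvedev and T. Scanlon. Invariant varieties for polynomial dynamical systems. \emph{Ann. of Math.} (2) 179 (2014), 81--177.

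\bibitem{Milnor} J. Milnor. On Latt\`es maps. In \emph{Dynamics on the Riemann sphere}, Eur. Math. Soc., 2006, 9--43.

\bibitem{NZ} H. Nie and S. Zhao. Commuting skew products and twisted rational maps. arXiv:2612.06103, 2026.

\bibitem{Pak_semi} F. Pakovich. On semiconjugate rational functions. \emph{Geom. Funct. Anal.} 26 (2016), 1217--1243.

\bibitem{Pak_finite} F. Pakovich. Finiteness theorems for commuting and semiconjugate rational functions. \emph{Conform. Geom. Dyn.} 24 (2020), 202--229.

\bibitem{Pak_curves} F. Pakovich. Invariant curves for endomorphisms of $\PP\times\PP$. \emph{Math. Ann.} 385 (2023), 259--307.

\bibitem{Pak_genus} F. Pakovich. Lower bounds for genera of fiber products. \emph{Int. Math. Res. Not.}, 2023.

\bibitem{Ritt} J.F. Ritt. Permutable rational functions. \emph{Trans. Amer. Math. Soc.} 25 (1923), 399--448.

\bibitem{Silverman} J.H. Silverman. \emph{The arithmetic of elliptic curves}. Second edition, Springer, 2009.

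\bibitem{Stichtenoth} H. Stichtenoth. \emph{Algebraic function fields and codes}. Second edition, Springer, 2009.

\bibitem{Zannier} U. Zannier. Ritt's second theorem in arbitrary characteristic. \emph{J. Reine Angew. Math.} 445 (1993), 175--203.

\end{thebibliography}

\end{document}
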